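\documentclass[a4paper, reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\grad}{\mathrm{grad}}
\renewcommand{\div}{\mathrm{div}}
\renewcommand{\S}{\Sigma}
\renewcommand{\d}{\partial}
\renewcommand{\b}{\beta}
\renewcommand{\o}{\omega}
\newcommand{\n}{\nabla}
\newcommand{\de}{\delta}
\newcommand{\hq}{\hat q}
\newcommand{\CC}{\mathcal C}
\newcommand{\UU}{\mathcal U}
\newcommand{\BB}{\mathcal B}
\newcommand{\NN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
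\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{assumption}[thm]{Assumption}

\title[Generic curvature blow-up]{Generic curvature blow-up in cosmological vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that generic smooth vacuum initial data of constant positive mean curvature, on any closed oriented $3$-manifold, develop unbounded curvature to the past.
The curvature is measured by the observers normal to the constant mean curvature foliation, and it exceeds every power less than one of the mean curvature.
No symmetry, smallness or analyticity is assumed.
In this sense, the singularity predicted by Hawking's theorem is generically a curvature singularity.
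We show that a non-flat spacetime with smaller curvature contains very large regions which are close to the Misner spacetime, whether or not it has a Cauchy horizon.
The main ingredient is a blue-shift estimate in these regions, which is violated after an arbitrarily small perturbation of the initial data.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A basic problem in General Relativity is to decide whether the geodesic incompleteness predicted by the singularity theorems comes with large curvature.
By Hawking's theorem \cite{HE73}, a vacuum spacetime with a compact Cauchy hypersurface of positive mean curvature is past timelike incomplete.
The curvature need not blow up: the Misner and Taub spacetimes end at compact Cauchy horizons, where it stays bounded.
Penrose's strong cosmic censorship conjecture suggests that such behaviour is exceptional.

Without symmetry or smallness assumptions, the main evidence for this in the cosmological setting comes from the programme of Moncrief and Isenberg \cite{MI83}.
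Petersen-R\'acz \cite{PR} and Petersen \cite{Pet} proved that a compact Cauchy horizon with constant non-zero surface gravity in a smooth vacuum spacetime is a Killing horizon.
By work of Reiris-Bustamante \cite{RB} and Gurriaran-Minguzzi \cite{GM}, it suffices that one generator is incomplete.
Such spacetimes have a symmetry and are therefore not generic.

These arguments start from a smooth compact horizon, and a bound on the curvature does not provide one.
Already for flat spacetimes with compact Cauchy hypersurfaces, the initial singularity of the universal cover can be a point or a real tree \cite{Mess, Bon}.
Moreover, a bound on the curvature does not directly control any of its derivatives.

The purpose of this paper is to show that bounded curvature is itself non-generic.
We work with initial data of constant mean curvature (CMC).
Anderson \cite{And01} proved that to the past of such data, either the curvature blows up along the CMC foliation, or the mean curvature of the leaves tends to infinity.
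His theorem gives no information on the curvature in the second case, which is the one expected to occur.
We prove that for generic data the curvature blows up in \emph{both} cases, see \textbf{Theorem \ref{thm: main}}.
The proof combines a structure theorem for spacetimes with small curvature, \textbf{Theorem \ref{thm: structure}}, with a blue-shift estimate for the non-linear equations, \textbf{Theorem \ref{thm: blue}}.
We construct neither an extension of the spacetime nor a Killing vector field.

\subsection{Main results}

Let $\S$ be a closed connected oriented $3$-manifold.

\begin{definition}[Initial data]
Let $\CC$ be the set of pairs $(q, k)$ of a smooth Riemannian metric and a smooth symmetric $2$-tensor on $\S$, such that
\[
	\Scal_q = \abs k^2 - 1, \quad \div(k) = 0, \quad \tr(k) = 1.
\]
We equip $\CC$ with the $C^\infty$-topology.
\end{definition}

These are the vacuum initial data of mean curvature $1$.
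Any other non-zero constant is reduced to this one by scaling and time reversal.
The space $\CC$ is non-empty \cite{Ise} and completely metrisable.

Let $(M, g)$ be the maximal globally hyperbolic vacuum development of $(q, k) \in \CC$.
Our convention is that positive mean curvature means expansion to the future.
For each $H > 0$, there is at most one compact spacelike Cauchy hypersurface in $M$ with constant mean curvature $H$.
By the implicit function theorem, it persists under small changes of $H$ and $g$, see \cite{MT}.

\begin{definition}[Past CMC foliation]
The \emph{past CMC foliation} is the maximal smooth foliation by compact spacelike Cauchy hypersurfaces $\S_t$, for $t \in (t_*, 1]$ with $t_* \geq 0$, such that $\S_1 = \S$ and $\S_t$ has mean curvature $H = 1/t$.
We denote its future unit normal by $n$ and measure spacetime tensors with the Riemannian metric $g + 2 n^\flat \otimes n^\flat$.
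\end{definition}

The foliation is canonical, so $\abs{\Rm}$ is determined by the spacetime alone.
We have $\abs \Rm^2 = 8(\abs E^2 + \abs B^2)$, where $E$ and $B$ are the electric and magnetic parts of the curvature tensor $\Rm$.
Up to the constant, this is the norm used in \cite{And01}.

\subsubsection{Curvature blow-up}

Our main result is the following:

\begin{thm}[Generic curvature blow-up] \label{thm: main}
Let $\gamma < 1$ and $\Lambda > 0$.
The set of data in $\CC$ for which
\[
	\abs \Rm > \Lambda H^\gamma
\]
at some point of the past CMC foliation is open and dense.
\end{thm}

Baire's theorem now gives:

\begin{cor} \label{cor: main}
There is a dense $G_\de$-subset of $\CC$, on which
\[
	\limsup_{t \to t_*} \ t^\gamma \max_{\S_t} \abs \Rm = \infty
\]
for every $\gamma < 1$.
In particular, the curvature is unbounded for generic data.
\end{cor}

Genericity cannot be dropped:

\begin{example}[The Misner spacetime] \label{ex: Misner}
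Let
\[
	M = (0, \infty) \times T^3, \quad g = -dt^2 + t^2 dx^2 + dy^2 + dz^2.
\]
This spacetime is flat and the level sets of $t$ have mean curvature $1/t$.
Their volume is proportional to $t$, and their normalised Weingarten map $k/H$ is the orthogonal projection onto the $x$-direction.
The Taub spacetimes are non-flat examples with bounded curvature.
\end{example}

\begin{remark}
Corollary \ref{cor: main} is not the strong cosmic censorship conjecture.
It gives blow-up of $\abs \Rm$ along a sequence of points.
We do not prove inextendibility, or blow-up of a scalar polynomial in the curvature.
We also do not reach the rate $H^2$ of the non-flat Kasner spacetimes.
\end{remark}

\subsubsection{Spacetimes with small curvature}

Our second result says that every non-flat exception resembles Example \ref{ex: Misner} on most of its volume.

\begin{thm}[Structure of the exceptional spacetimes] \label{thm: structure}
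Assume that $\abs \Rm \leq \Lambda H^\gamma$ on the past CMC foliation, for some $\gamma < 1$.
Then $t_* = 0$.
If $(M, g)$ is not flat, then there are constants $c, C > 0$ such that
\[
	ct \leq \vol(\S_t) \leq Ct, \qquad \frac1{\vol(\S_t)} \int_{\S_t} \abs{1 - \frac{\abs k^2}{H^2}} d\vol \leq Ct
\]
for all $t \in (0, 1]$.
\end{thm}

\subsubsection{Relation to previous literature}

Generic curvature blow-up in vacuum is known in several symmetry classes.
See Chru\'sciel-Isenberg-Moncrief \cite{CIM} for polarised Gowdy spacetimes, and Ringstr\"om \cite{Rin00, Rin09} for Bianchi VIII and IX and for $T^3$-Gowdy spacetimes.
Without symmetries, Fournodavlos-Luk \cite{FL} constructed vacuum solutions with Kasner-like singularities, and Fournodavlos-Rodnianski-Speck \cite{FRS} proved stable big bang formation in the subcritical regime.
Oude Groeniger-Petersen-Ringstr\"om \cite{OPR} ask whether large mean curvature forces curvature blow-up, and prove this for a large class of subcritical CMC data with a scalar field.
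All these works describe the singularity in far more detail than we do.
However, the subcritical regime does not include the $3+1$-dimensional vacuum equations without symmetry, where oscillatory behaviour is expected.
For recent perturbative results near Kerr black holes, see \cite{Gur, OAI}.

Clarke \cite{Cla} and R\'acz \cite{Racz} deduce forms of curvature blow-up in general globally hyperbolic spacetimes.
They assume inextendibility and a condition excluding algebraically special curvature, neither of which is known for generic data.
Lott \cite{Lott} uses volume monotonicity to find Kasner-like regions near crushing singularities, under a scale invariant curvature bound.
Theorem \ref{thm: structure} is in the same spirit, with a stronger assumption and a quantitative conclusion.

The idea that a blue-shift destroys regular boundaries goes back to Penrose and, for the Taub spacetime, to Misner-Taub \cite{MiT}.
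Christodoulou \cite{Chr} turned it into a non-linear genericity theorem in spherical symmetry.

\subsection{Strategy of the proofs}

In Example \ref{ex: Misner}, a linearised gravitational wave travelling in the $x$-direction has curvature of size $t^{-2}$.
However small its amplitude, it eventually violates the bound $\abs \Rm \leq \Lambda t^{-\gamma}$.
We assume that this bound holds for an open set of data and use such a wave to reach a contradiction.
There are three difficulties.

The first is to find a region which looks like the Misner spacetime.
We show that the leaves are almost convex.
Their total scalar curvature is then almost monotone, and the Bel-Robinson energy shows that their volume is comparable to $t$, unless the spacetime is flat.
This gives Theorem \ref{thm: structure}.
For each small $t_1$, we deduce that there is a region, starting at $\S_{t_1}$, which is close to the Misner spacetime for a logarithmic time which is a \emph{power} of $1/t_1$.

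The second is to follow the wave non-linearly, since a perturbation also moves the singularity.
We never compare two solutions to the past of $\S_{t_1}$.
Instead, we prove an inequality on $\S_{t_1}$ for each single solution satisfying the curvature bound: the components of $\n^m \Rm$ of extreme boost weight cannot dominate the others.
If they did, they would continue to do so, and $t^{m+2}\n^m \Rm$ would hardly decay.
By interpolation, this contradicts the decay of $t^2 \Rm$.

The third is that the perturbation must be small at $t = 1$.
We insert a wave at $\S_{t_1}$ and solve to the future, losing only a power of $t_1$.
A frequency which is a large power of $1/t_1$ compensates for this.
The contradiction then appears after a logarithmic time proportional to $\log(1/t_1)$, well within the lifetime of the Misner region.

Theorems \ref{thm: structure} and \ref{thm: blue} are proven in Section \ref{sec: blue} and Theorem \ref{thm: main} in Section \ref{sec: generic}.

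\section{The blue-shift estimate} \label{sec: blue}

It suffices to consider $\gamma \in [0, 1)$.
We write $\b := 2 - \gamma$ and assume the following throughout this section.

\begin{assumption} \label{ass: small}
For fixed $\Lambda > 0$ and $\b \in (1, 2]$, the past CMC foliation of $(q, k) \in \CC$ satisfies
\[
	t^2 \abs \Rm \leq \Lambda t^\b.
\]
\end{assumption}

\begin{notation}
A constant is \emph{uniform} if it depends only on $\Lambda$, $\b$, the order $m$ of differentiation under consideration and a bound for $q$, $q^{-1}$ and $k$ in $C^{m_0}(\S)$.
The integer $m_0 = m_0(\Lambda, \b)$ is fixed in the proof of Lemma \ref{le: R1}.
In this section, $c$ and $C$ are positive uniform constants, and ``small $t$'' refers to a uniform threshold, unless we say otherwise.
\end{notation}

\subsection{The CMC time function}

Identifying the leaves along $n$, we write $g = -N^2 dt^2 + q_t$.
Let $k_t$ be the second fundamental form of $\S_t$ and define
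\begin{gather*}
	s := -\log t, \quad \hq := t^{-2} q_t, \quad P := t\, q_t^{-1} k_t, \quad f := 1 - \abs P^2, \\
	d\mu := t^{-1} d\vol_{q_t}, \quad R_j := t^{j+2} \abs{\n^j \Rm}.
\end{gather*}
A prime on a function of time denotes $d/ds$.
On a leaf, the connection $D$, the Laplacian $\Delta$, norms of spatial tensors and the balls $\BB_r(x)$ refer to $\hq$.
Let $\hat E$ and $\hat B$ be the endomorphisms $t^2 E$ and $t^2 B$.
We have $\tr(P) = 1$, and the Gauss, Codazzi and evolution equations read
\begin{gather}
	\Ric_{\hq} = \hat E + P^2 - P, \quad \mathrm{curl}(P) = \hat B, \quad \div(P) = 0, \label{eq: GC} \\
	-\Delta N + \abs P^2 N = 1, \label{eq: lapse} \\
	\d_s \hq = 2\hq(1 - NP), \quad \d_s P = N(P^2 + \hat E) - P - D^2 N. \label{eq: evolution}
\end{gather}
Commuting derivatives in \eqref{eq: GC} gives Simons' identity
\begin{equation} \label{eq: Simons}
	\Delta P = \abs P^2 P - \tr(P) P^2 + D * \hat B + \hat E * P,
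\end{equation}
where $*$ denotes universal linear combinations of contractions.

The leaves may collapse, so we apply elliptic estimates on \emph{lifted balls}.
If a closed Riemannian $3$-manifold has bounded Ricci curvature, we pull back its metric by the exponential map at a point.
Around the origin there are then harmonic coordinates on a ball of definite radius $r_0$, in which the metric is uniformly positive and bounded in $W^{2, p}$ for each $p < \infty$, see \cite{And90}.

Entire spacelike CMC hypersurfaces in Minkowski space are convex, by Cheng-Yau \cite{CY} and Treibergs \cite{Tre}.
We need a quantitative version, which involves no derivatives of the curvature.

\begin{lemma}[Almost convexity] \label{le: convex}
There is a universal constant $C$, such that $P \geq -C \max_{\S_t} R_0$ on $\S_t$.
\end{lemma}
\begin{proof}
In this proof only, we rescale the spacetime metric so that the Weingarten map $P$ of the leaf satisfies $\max \abs P = 1$.
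Then $h := \tr(P) \in (0, \sqrt 3]$.
Let $\epsilon$ be the maximum of $\abs \Rm$ on the leaf and let $-\lambda$ be the minimum of the least eigenvalue of $P$.
Since $h \leq \sqrt3$, it suffices to show that $\lambda \leq C_1 \epsilon$ for a universal $C_1 \geq 1$.

Assume that $\lambda > C_1 \epsilon$.
Then $\epsilon \leq 1$, so the Ricci curvature of the leaf is universally bounded.
Take a lifted ball $\{\abs y \leq r_0\}$, centred where $-\lambda$ is attained, and solve
\[
	\Delta Z = D * \hat B + \hat E * P
\]
with zero boundary values.
The $W^{1, p}$-estimate with $p > 3$ gives $\abs Z \leq C\epsilon$.
For a small $\eta > 0$, consider
\[
	\psi := -\lambda_{\min}(P - Z) - \eta \lambda \abs y^2.
\]
We have $\psi(0) \geq \lambda - C\epsilon$, whereas $\psi \leq \lambda - \eta \lambda r_0^2$ on the boundary.
If $C_1$ is large in terms of $\eta$, then $\psi$ has an interior maximum, at which a unit eigenvector $v$ for $\lambda_{\min}(P - Z)$ satisfies $\langle Pv, v \rangle \leq -\lambda/2$.
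Extending $v$ by radial parallel transport and using \eqref{eq: Simons}, we get at this point
\[
	0 \geq -\abs P^2 \langle Pv, v \rangle + h \abs{Pv}^2 - C\eta\lambda \geq \frac\lambda2 \max\left(\frac{h^2}3, \frac{\lambda^2}4\right) - C\eta\lambda.
\]
Since $1 = \max \abs P \leq h + 4\lambda$, this is a contradiction if $\eta$ is a small enough universal constant.
\end{proof}

\begin{cor} \label{cor: basic}
We have $P \geq -Ct^\b$ and $f \geq -Ct^\b$, and
\begin{gather}
	\abs{P - P^2} + \abs{\Ric_{\hq}} \leq C(\abs f + t^\b), \label{eq: projection} \\
	(1 + Ct^\b)^{-1} \leq N \leq 3, \quad t\abs{\n n} \leq C, \quad \mu(\S_t) \leq C. \label{eq: basic}
\end{gather}
\end{cor}
\begin{proof}
The eigenvalues $p_i$ of $P$ lie in $[-Ct^\b, 1 + Ct^\b]$.
The numbers $p_i(1 - p_i)$ are therefore at least $-Ct^\b$, and their sum is $f$.
This gives the bound on $f$ and \eqref{eq: projection}.
The bounds on $N$ follow from \eqref{eq: lapse} and the maximum principle, since $1/3 \leq \abs P^2 \leq 1 + Ct^\b$.
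Elliptic estimates on lifted balls give $\abs{DN} \leq C$ and hence the bound on $\n n$.
Finally, $\d_s d\mu = (1 - N) d\mu \leq Ct^\b d\mu$.
\end{proof}

\subsection{Formulating the theorem}

Let $\de_0 > 0$ be a small universal constant, to be fixed in Lemma \ref{le: Liouville}.
Where $f \leq \de_0$ and $t$ is small, \eqref{eq: projection} shows that $P$ is close to a projection of rank one.
Its largest eigenvalue is then simple, with a unit eigenvector $\xi$ (with respect to $g$), unique up to sign.
Complete
\[
	\ell_\pm := (n \pm \xi)/\sqrt2
\]
to a frame by orthonormal vectors $e_2, e_3$ orthogonal to $n$ and $\xi$.
The \emph{boost weight} of a component of a covariant tensor in this frame is the number of entries $\ell_+$ minus the number of entries $\ell_-$.
This decomposes the tensors orthogonally, and changing the sign of $\xi$ only changes the sign of the weights.
The weights of $\n^m \Rm$ lie between $-(m+2)$ and $m+2$.

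\begin{definition}
Let $R_m^\perp$ be the norm of the part of $t^{m+2}\n^m \Rm$ whose boost weights are different from $\pm(m+2)$.
\end{definition}

A plane wave travelling in the direction $\pm\xi$ has only the extreme weights.
The next theorem therefore says that such waves cannot dominate.

\begin{thm}[The blue-shift estimate] \label{thm: blue}
For each $m \geq 2$, there is a uniform constant $K$ with the following property.
Let $A > 0$ and let $t_1$ be smaller than a threshold depending only on $A$ and uniform constants.
Assume that $f < \de_0$ on a ball $\BB \subset \S_{t_1}$ with centre $x$ and radius $t_1^{-1/13}$, and that
\[
	\int_{\S_{t_1}} R_{m+1}^2 \, d\mu \leq t_1^{-A}.
\]
Then
\[
	\int_{\BB_1(x)} R_m^2 \, d\mu \leq K \int_\BB (R_m^\perp)^2 \, d\mu + K.
\]
\end{thm}

It is essential that the constants involve only $m_0$ derivatives of the initial data, however large $m$ is.

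\subsection{Energy estimates}

We begin with a version of Hamilton's interpolation inequalities \cite[Sec.\ 12]{Ham}.
They need no bound on the injectivity radius.

\begin{lemma}[Interpolation] \label{le: interpolation}
Let $\theta > 0$ be a Lipschitz function on $\S_t$ with $\abs{D\theta} \leq \theta$, and let $\norm\cdot_p$ be the norm of $L^p(\theta\, d\mu)$.
Write $I_m := \norm{R_m}_2 + \norm{R_0}_2$.
For $1 \leq j \leq m$ and $a + b \leq m$, we have
\begin{align}
	\norm{R_j}_{2m/j} &\leq C \norm{R_0}_\infty^{1 - j/m} I_m^{j/m}, \label{eq: int infty} \\
	\norm{R_j}_2 &\leq C \norm{R_0}_2^{1 - j/m} I_m^{j/m}, \label{eq: int two} \\
	\norm{R_a R_b}_2 &\leq C \norm{R_0}_\infty I_m. \label{eq: product}
\end{align}
\end{lemma}
\begin{proof}
After multiplying $g$ by $t^{-2}$ and by a large uniform constant, we may assume that $R_j = \abs{\n^j \Rm}$, that $\abs{\n n} \leq 1$ and that $\norm{R_0}_\infty$ is small in terms of $m$.
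Let $\n^\top$ be the restriction of $\n$ to directions tangent to the leaf.
The vacuum Bianchi identities express $\n_n \Rm$ linearly in terms of $\n^\top \Rm$.
Commuting a tangential derivative to the outermost position, we thus get
\[
	R_j \leq C \abs{\n^\top \n^{j-1} \Rm} + C \sum_{a + b = j - 2} R_a R_b.
\]
For any tensor $u$, integration by parts in $\int \abs{\n^\top u}^p \theta\, d\mu$ and H\"older's inequality give
\[
	\norm{\n^\top u}_p^2 \leq C \norm u_{p_-} \norm{\abs{\n^2 u} + \abs{\n u}}_{p_+}, \qquad \frac2p = \frac1{p_-} + \frac1{p_+}, \quad p \geq 2.
\]
Let $U_j := R_0 + \hdots + R_j$ and $x_j := \norm{U_j}_{2m/j}$.
For $1 \leq j < m$, these two estimates and H\"older's inequality imply
\[
	x_j \leq C (x_{j-1} x_{j+1})^{1/2} + C \sum_{i = 1}^{j-1} x_i x_{j-i}.
\]
If $x_i^2 \leq C x_{i-1} x_{i+1}$ for all $1 \leq i < j$, then the sum is at most $C x_0 x_j$ and can be absorbed.
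By induction, $x_j^2 \leq C x_{j-1} x_{j+1}$ for all $1 \leq j < m$, so $x_j \leq C x_0^{1 - j/m} x_m^{j/m}$.
Applying this with $a + b$ in place of $m$ gives $\norm{R_a R_b}_2 \leq C x_0 \norm{U_{a+b}}_2$.

Now let $y_j := \norm{U_j}_2$.
The same two estimates, with $p = p_\pm = 2$, give $y_j^2 \leq C y_{j-1} y_{j+1}$ and hence $y_j \leq C y_0^{1 - j/m} y_m^{j/m}$.
Since $y_m \leq \norm{R_m}_2 + y_{m-1}$, Young's inequality gives $x_m = y_m \leq C I_m$.
All three claims follow.
\end{proof}

For $m \geq 1$, the tensor $u := \n^{m-1} \Rm$ satisfies the wave equation
\[
	\n^c \n_c u = \sum_{a + b = m - 1} \n^a \Rm * \n^b \Rm.
\]
Given a non-negative symmetric bilinear form $\fa$ on tensors of this type, define
\[
	T_{ab} := \fa(\n_a u, \n_b u) - \tfrac12 g_{ab}\, \fa(\n^c u, \n_c u).
\]
For any vector field $X$, we have
\begin{align}
	\div(T(X)) &= T^{ab} \n_a X_b + (\n^c \fa)(\n_c u, \n_X u) - \tfrac12 (\n_X \fa)(\n^c u, \n_c u) + \NN, \label{eq: div T} \\
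	\Big(\int_{\S_t} T(n, X)\, d\vol\Big)' &= t \int_{\S_t} N \div(T(X))\, d\vol, \label{eq: Stokes}
\end{align}
where $\NN := \fa(\n^c \n_c u, \n_X u) + X^b \fa(\n^c u, [\n_c, \n_b] u)$.
If $\fa$ and $X$ are bounded, then \eqref{eq: product} gives
\begin{equation} \label{eq: nonlinear}
	t^{2m+4} \int_{\S_t} \abs \NN \theta\, d\vol \leq C t^\b \int_{\S_t} (R_m^2 + R_0^2)\, \theta\, d\mu.
\end{equation}

\begin{lemma}[Polynomial bounds] \label{le: polynomial}
We have $t_* = 0$, and $F_m := \int_{\S_t} R_m^2\, d\mu$ satisfies
\begin{equation} \label{eq: crude}
	\abs{F_m'} \leq C(F_m + 1), \quad m \geq 1.
\end{equation}
Moreover, $ct^C q_1 \leq q_t \leq Ct^{-C} q_1$ and $R_1 + R_2 \leq Ct^{-C}$, with exponents depending only on $\Lambda$ and $\b$.
In a fixed finite atlas of $\S$, each spacetime derivative of $g$ and $g^{-1}$ is bounded by $Ct^{-C}$, where this last constant depends on the order of the derivative and need not be uniform.
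\end{lemma}
\begin{proof}
Let $X = n$ and let $\fa$ be the scalar product induced by $g + 2n^\flat \otimes n^\flat$.
Then $2T(n, n) = \abs{\n^m \Rm}^2$, and \eqref{eq: crude} follows from \eqref{eq: basic} and (\ref{eq: div T}--\ref{eq: nonlinear}).
Each $F_m$ thus grows at most like a power of $1/t$.
The bounds on $q_t$ follow from \eqref{eq: evolution}, so the Sobolev constants of the leaves also grow at most polynomially.
Since $\abs{DR_j} \leq C(R_{j+1} + R_j)$, two Sobolev embeddings bound $\max R_j$ polynomially in terms of $F_0, \hdots, F_{j+2}$.

Elliptic estimates for \eqref{eq: GC} and \eqref{eq: lapse} on lifted balls now give, inductively, polynomial bounds for all $D^j P$ and $D^j N$.
The time derivative of the Christoffel symbols of $q_t$ has the form $D * (Nk_t)$.
Integrating this and its spatial derivatives gives polynomial bounds in a fixed atlas.
Time derivatives are estimated using \eqref{eq: evolution} and the time derivatives of \eqref{eq: lapse}.

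If $t_* > 0$, then $(q_t, k_t)$ would converge smoothly to CMC vacuum data as $t \to t_*$.
By local existence and maximality, these data would be induced on a Cauchy hypersurface in $M$, and the foliation would continue beyond it.
Hence $t_* = 0$.
\end{proof}

\subsection{A Gaussian time function}

The constants in \eqref{eq: crude} are too large for our purposes, because of the lapse.
We get better ones by using the distance from an earlier leaf.
This is a substitute for the cosmological time function of a flat spacetime, c.f.\ \cite{Bon}.

\begin{prop}[The Gaussian time function] \label{prop: Gauss}
There is a uniform $t_0 > 0$ with the following property.
For $0 < \sigma < t_0$, let $\tau$ be $\sigma/2$ plus the Lorentzian distance from $\S_\sigma$.
Then $\tau$ is smooth on $\{\sigma \leq t \leq t_0\}$, and $X := -\grad(\tau)$ is a future unit geodesic vector field, with
\[
	t/2 \leq \tau \leq 3t, \quad -g(X, n) \leq C.
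\]
The eigenvalues $\pi_1 \geq \pi_2 \geq \pi_3$ of $\tau \n X$ on $X^\perp$ satisfy
\begin{gather}
	-C\tau^\b \leq \pi_i \leq 1 + C\tau^\b, \label{eq: pi bounds} \\
	\abs{\tau \d_X \pi_i - \pi_i(1 - \pi_i)} \leq C\tau^\b, \label{eq: Riccati}
\end{gather}
the latter almost everywhere along each integral curve.
The constants are independent of $\sigma$.
\end{prop}
\begin{proof}
Choose $t_0$ such that $1/2 \leq N \leq 3$ for $t \leq t_0$.
This gives $t/2 \leq \tau \leq 3t$.
Every point of the slab is reached by a maximising unit geodesic normal to $\S_\sigma$.
Let $X$ be its velocity and $v := -g(X, n)$.
Then $dt/d\tau = v/N$, and \eqref{eq: basic} implies
\[
	\abs{\frac{d \log v}{d \log t}} \leq C.
\]
Since $v = 1$ on $\S_\sigma$, this bounds $v$ for $t \leq 100\sigma$.
For larger $t$, the part of the geodesic between $\S_{t/100}$ and $\S_t$ has length at least $t/2 - 3t/100 > t/3$ and at most $3t/\min v$.
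Hence $v \leq 9$ somewhere on this part, and $v \leq C$ on all of it.

The curvature in the frame of $X$ is therefore bounded by $C\tau^{\b - 2}$.
The Riccati equation now gives \eqref{eq: Riccati} along each maximising segment, up to the first focal point.
On $\S_\sigma$, the $\pi_i$ are the eigenvalues of $P/2$.
Since $\b > 1$, the functions $-C_1\tau^\b$ and $1 + C_1\tau^\b$ are lower and upper barriers for \eqref{eq: Riccati}, if $C_1$ is large and $t_0$ is small.
This proves \eqref{eq: pi bounds}.
In particular, no closed maximising segment in the slab contains a focal point.

It remains to exclude cut points.
The future cut locus of a compact spacelike Cauchy hypersurface is closed, and a cut point which is not focal is reached by two maximising normal geodesics, see \cite{TG}.
Assume that the slab contains cut points, and let $z$ be one with minimal $t$.
The normal exponential map is a local diffeomorphism at both preimages of $z$.
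Points close to $z$ with smaller $t$ are therefore also reached by two normal geodesics.
Neither has met the cut locus, so both are maximising and end at a cut point.
This contradicts the choice of $z$.
\end{proof}

As a first application, we control one derivative of the curvature.

\begin{lemma} \label{le: R1}
We have $R_1 \leq Ct^{1/6}$.
Consequently, on lifted balls, $\hq$ and $N$ are uniformly bounded in $C^{2, 1/2}$ and $P$ is uniformly bounded in $C^{1, 1/2}$.
In particular, $\abs{Df} + \abs{\d_s f} \leq C$.
\end{lemma}
\begin{proof}
Let $X$ be as in Proposition \ref{prop: Gauss} and let $\fa$ be induced by $g + 2X^\flat \otimes X^\flat$.
The tensor $u = \n^{m-1}\Rm$ has rank $m + 3$.
We have $\n_X \fa = 0$, and the derivative of $\fa$ along the $i$-th unit eigenvector of $\n X$ is bounded by $2(m+3)\abs{\pi_i}\tau^{-1}\fa$.
By \eqref{eq: div T} and the Cauchy-Schwarz inequality,
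\[
	\abs{\div(T(X)) - \NN} \leq \big(3 + 2\sqrt3(m+3)\big) \frac{1 + C\tau^\b}\tau T(X, X) \leq \frac a\tau T(X, X),
\]
where $a := 7m/2 + 14$, after decreasing $t_0$ independently of $m$.
Hence
\[
	\div(\tau^a T(X)) \leq \tau^a \abs \NN.
\]
The flux $\Phi := \int_{\S_t} \tau^a T(n, X)\, d\vol$ is comparable to $t^{a - 2m - 3} F_m$.
By \eqref{eq: Stokes} and \eqref{eq: nonlinear}, we get $\Phi' \leq Ct^\b(\Phi + 1)$, so $\Phi$ is bounded independently of $\sigma$.
Thus
\[
	F_m \leq Ct^{-3m/2 - 11},
\]
where $C$ now depends on $m + 2$ derivatives of the data.
Since $\b > 1$, estimate \eqref{eq: int infty} with $\theta = 1$ gives
\[
	\norm{R_1}_{2m} \leq Ct^{1/4 - 7/m}.
\]
If $\max R_1 \geq t$, then Lemma \ref{le: polynomial} shows that $R_1 \geq \frac12 \max R_1$ on a set of $\mu$-measure at least $ct^{C_2}$, where $C_2$ depends only on $\Lambda$ and $\b$.
In this case $\max R_1 \leq Ct^{1/4 - (7 + C_2)/m}$.
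We fix $m \geq 12(7 + C_2)$ and set $m_0 := m + 2$.

It follows that $D\hat E$ and $D\hat B$ are bounded.
The remaining claims follow from elliptic estimates for \eqref{eq: GC} and \eqref{eq: lapse} (decreasing $r_0$), and from \eqref{eq: evolution}.
\end{proof}

\subsection{The volume of the leaves}

\begin{prop} \label{prop: volume}
If $\liminf_{t \to 0} \mu(\S_t) = 0$, then $(M, g)$ is flat.
\end{prop}
\begin{proof}
Fix $t_1 < t_0$ and apply Proposition \ref{prop: Gauss} with $\sigma < t_1$.
For a large uniform constant $C_1$, define
\[
	Z_\sigma := \{t_1 \leq t \leq t_0\} \cap \{\pi_2 < 1 - C_1\tau^\b\}.
\]
Decreasing $t_0$, we assume that $C_1\tau^\b \leq 1/2$.
We claim that
\begin{equation} \label{eq: Z small}
	\vol_g(Z_\sigma) \leq C(t_1)\, \mu(\S_\sigma).
\end{equation}
Let $z \in Z_\sigma$ and $\eta := C_1\tau(z)^\b \geq C_1(t_1/2)^\b$, and consider the integral curve of $X$ from $\S_\sigma$ to $z$.
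By \eqref{eq: Riccati}, $\pi_2$ increases along this curve whenever it is close to $1 - \eta$.
Hence $\pi_3 \leq \pi_2 \leq 1 - \eta$ on the whole curve, and so
\[
	\eta\pi_i \leq \tau\d_X\pi_i + C\tau^\b, \qquad \int \pi_i \frac{d\tau}\tau \leq \frac C\eta, \qquad i = 2, 3.
\]
The Jacobian of the normal exponential map at $z$ is therefore
\[
	\exp\Big(\int (\pi_1 + \pi_2 + \pi_3)\frac{d\tau}\tau\Big) \leq \frac{C(t_1)}\sigma.
\]
This proves \eqref{eq: Z small}.

Let now $E$ and $B$ be the electric and magnetic parts of $\Rm$ with respect to $X$, and let $Q$ be the Bel-Robinson tensor, normalised by
\[
	\varrho := Q(X, X, X, X) = \abs E^2 + \abs B^2.
\]
It is divergence free, and $Q(\cdot, \cdot, X, X) = \varrho\, g - 2(E^2 + B^2)$ on $X^\perp$, see \cite[Ch.\ 7]{CK}.
The future directed current $J := -Q(\cdot, X, X, X)^\sharp$ thus satisfies
\[
	\tau\div(J) = \sum_{i = 1}^3 \pi_i b_i, \qquad b_i := 6\big(\abs{Ev_i}^2 + \abs{Bv_i}^2\big) - 3\varrho,
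\]
where $v_i$ are orthonormal eigenvectors of $\n X$.
Note that $b_1 + b_2 \leq 0$ and $b_1 + b_2 + b_3 = -3\varrho$.
In the slab $\{t_1 \leq t \leq t_0\}$, outside $Z_\sigma$, we have $\pi_1, \pi_2 = 1 + O(\tau^\b)$ and consequently
\begin{align*}
	\tau\div(J) &\leq (1 - \pi_3)(b_1 + b_2) - 3\pi_3\varrho + C\tau^\b\varrho \leq C\tau^\b\varrho, \\
	\tau\div(X) &\geq 2 - C\tau^\b.
\end{align*}
Since $d\tau(J) = \varrho$, it follows for a large uniform $C$ that
\[
	\div\big(e^{-C\tau^\b} J\big) \leq 0 \leq \div\big(\tau^{-2} e^{C\tau^\b} X\big)
\]
there.
On $Z_\sigma$, both divergences are bounded independently of $\sigma$.
The fluxes of $J$ and $X$ through a leaf are uniformly comparable to $\int \abs\Rm^2 d\vol$ and to the volume, respectively.
We apply the divergence theorem on the slab, and let $\sigma \to 0$ along a sequence with $\mu(\S_\sigma) \to 0$.
By \eqref{eq: Z small}, we get $\vol(\S_{t_1}) \leq Ct_1^2$ and
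\[
	\int_{\S_{t_0}} \abs\Rm^2 d\vol \leq C \int_{\S_{t_1}} \abs\Rm^2 d\vol \leq Ct_1^{2\b - 2},
\]
with $C$ independent of $t_1$.
Letting $t_1 \to 0$ shows that $\Rm = 0$ on a Cauchy hypersurface.
By uniqueness for the Bianchi equations, $\Rm = 0$ on $M$.
\end{proof}

The next estimate uses an analogue of Reilly's variational formula \cite{Rei}.

\begin{prop} \label{prop: scalar}
We have $\int_{\S_t} \abs f\, d\mu \leq Ct$.
\end{prop}
\begin{proof}
By the Hamiltonian constraint,
\[
	S(t) := -\frac12 \int_{\S_t} \Scal_{q_t}\, d\vol = \frac1{2t} \int_{\S_t} f\, d\mu.
\]
We use the first variation of the total scalar curvature, equation \eqref{eq: GC} and the identity $6\det P = 1 - 3\abs P^2 + 2\tr(P^3)$ to compute
\begin{align*}
	\frac{dS}{dt} &= \int_{\S_t} N \big\langle \Ric_{q_t} - \tfrac12\Scal_{q_t} q_t, k_t \big\rangle_{q_t} d\vol \\
		&= t^{-2} \int_{\S_t} N\big(3\det P + \tr(\hat EP)\big)\, d\mu \geq -Ct^{\b - 2}.
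\end{align*}
The last step uses Corollary \ref{cor: basic}.
Since $\b > 1$, we get $S(t) \leq S(1) + C$.
The claim follows, because $f \geq -Ct^\b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: structure}]
Combine Lemma \ref{le: polynomial}, estimate \eqref{eq: basic} and Propositions \ref{prop: volume} and \ref{prop: scalar}.
\end{proof}

\subsection{Regions close to the Misner spacetime}

We first find a large ball in each late leaf on which $f$ is small.

\begin{prop}[Existence] \label{prop: ball}
Assume that $(M, g)$ is not flat.
For all $t$ below a threshold depending on $(M, g)$, there is an $x \in \S_t$ such that $f < t^{1/6}$ on the ball with centre $x$ and radius $t^{-1/12}$.
\end{prop}
\begin{proof}
Otherwise, every point of $\S_t$ lies within distance $L := t^{-1/12}$ of the set $Z := \{f \geq t^{1/6}\}$.
Let $r := ct^{1/6}$ and choose finitely many $x_i \in Z$ such that the balls $\BB_r(x_i)$ cover $Z$.
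By Lemma \ref{le: R1}, we have $f \geq t^{1/6}/2$ on these balls if $c$ is small.

The Voronoi cell $V_i$ of $x_i$ is star-shaped around $x_i$ and contained in $\BB_{L + r}(x_i)$.
It meets $Z$ only in $\BB_r(x_i)$.
By \eqref{eq: projection}, we have $\Ric_{\hq} \geq -C$ everywhere and $\Ric_{\hq} \geq -CL^{-2}$ on $V_i \setminus \BB_r(x_i)$.
Bishop-Gromov comparison along the radial geodesics in $V_i$ gives
\[
	\mu(V_i) \leq C(L/r)^3 \mu(V_i \cap \BB_r(x_i)).
\]
Summing over $i$ and using Proposition \ref{prop: scalar}, we get
\[
	\mu(\S_t) \leq Ct^{-3/4}\, t^{-1/6} \int_{\S_t} \abs f\, d\mu \leq Ct^{1/12}.
\]
For small $t$, this contradicts Proposition \ref{prop: volume}.
\end{proof}

Smallness of $f$ on a large ball improves at the centre:

\begin{lemma} \label{le: Liouville}
There is a universal $\de_0 > 0$ with the following property.
For each $\de > 0$, there are $L_\de, t_\de > 0$, depending only on $\de$ and uniform constants, such that if $t \leq t_\de$ and $f \leq \de_0$ on $\BB_{L_\de}(x) \subset \S_t$, then
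\begin{equation} \label{eq: close}
	\abs f + \abs{DP} + \abs{N - 1} + \abs{DN} + \abs{D^2N} \leq \de
\end{equation}
at $x$.
\end{lemma}
\begin{proof}
Consider sequences of spacetimes with the same uniform constants, and points $x_i \in \S_{t_i}$, where $t_i \to 0$ and $f \leq \de_0$ on balls around $x_i$ with radii tending to infinity.
By Lemma \ref{le: R1}, a subsequence of $(\hq, P, N)$ converges in $C^2 \times C^1 \times C^2$ on the lifted balls at $x_i$.
Each limit solves \eqref{eq: GC} and \eqref{eq: lapse} with $\hat E = \hat B = 0$, and has $P \geq 0$ and $0 \leq f \leq \de_0$.
By elliptic regularity it is smooth, with universal interior bounds on all derivatives.
It suffices to show that $f = 0$, $DP = 0$ and $N = 1$ in every limit.

In a limit, \eqref{eq: Simons} gives
\begin{equation} \label{eq: f equation}
	\frac12 \Delta f = \sum_{i < j} p_i p_j (p_i - p_j)^2 - \abs{DP}^2,
\end{equation}
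where $p_1 \geq p_2 \geq p_3 \geq 0$ are the eigenvalues of $P$.
Since $f = 2\sum_{i < j} p_i p_j$, the sum in \eqref{eq: f equation} is comparable to $f$ and to $p_2 + p_3$, if $\de_0$ is small.
Integrating against a cut-off function shows that $DP$ is $O(\sqrt{\de_0})$ in $L^2$ on a smaller ball.
By interpolation, $\abs{D^2P} \leq \epsilon(\de_0)$ on a ball of universal radius, where $\epsilon(\de_0) \to 0$ as $\de_0 \to 0$.

By a diagonal argument, there is a limit whose value of $f$ at the centre is maximal among all limits.
Since the points $x_i$ may be moved by a bounded distance, $f$ has a maximum at this centre.
There, \eqref{eq: f equation} gives $\abs{DP}^2 \geq cf$.

On the other hand, let $v$ be a unit vector at the centre, in the span of the last two eigenvectors, and transport it parallelly along a geodesic.
The function $\phi := \langle Pv, v \rangle$ is non-negative, with $\phi(0) \leq Cf$ and second derivative bounded by $\epsilon(\de_0)$.
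By Taylor's theorem, the square of its first derivative at $0$ is at most $Cf(\epsilon(\de_0) + \de_0)$.
This bounds the components $D_l P_{ij}$ with $i, j \in \{2, 3\}$.
They determine $DP$, which is totally symmetric and trace free.
Hence
\[
	cf \leq \abs{DP}^2 \leq Cf(\epsilon(\de_0) + \de_0)
\]
at the centre, with universal constants.
For small $\de_0$ this forces $f = 0$ there.
Thus $f = 0$ in every limit, and $DP = 0$ by \eqref{eq: f equation}.

Equation \eqref{eq: lapse} now reads $\Delta(N - 1) = N - 1$.
Choosing a limit with maximal $\abs{N - 1}$ at the centre, we conclude in the same way that $N = 1$ in every limit.
\end{proof}

It follows that the set where $f \geq \de_0$ spreads with finite speed:

\begin{prop}[Persistence] \label{prop: persistence}
Let $t_1$ be small and assume that $f < \de_0$ on $\BB_b(x) \subset \S_{t_1}$.
Let $\rho$ be the distance from $x$ in $\{t \leq t_1\}$ with respect to the Riemannian metric $ds^2 + \hq$.
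Then $f < \de_0$ on $\{\rho \leq cb - C\}$, and this set meets $\S_{t_1}$ only in $\BB_b(x)$.
\end{prop}
\begin{proof}
We first show that, on $\S_{t_1}$, the intrinsic distance from $x$ is at most $C\rho$.
Any path in $\{t \leq t_1\}$ lies in $\{t \geq \sigma\}$ for some $\sigma > 0$.
We project it to $\S_{t_1}$ along the vector field $X$ of Proposition \ref{prop: Gauss}.
If $Y \perp X$ is Lie transported to the future along $X$, then $\abs Y_g/\tau$ increases at most by a uniform factor, by \eqref{eq: pi bounds}.
Adding a multiple of $X$ to $Y$ does not increase $g(Y, Y)$.
Since $\tau$ is comparable to $t$ and $g(X, n)$ is bounded, the projection increases lengths at most by a uniform factor, as claimed.

Let $s_1 := -\log t_1$ and assume that $f(s, y) \geq \de_0$.
By Lemma \ref{le: R1}, there is a uniform $h_0 > 0$ such that $f(s - h, y) > \de_0/2$ for $0 \leq h \leq \min(h_0, s - s_1)$.
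By Lemma \ref{le: Liouville}, there is then a point in the leaf at time $s - h$, within distance $L_{\de_0/2}$ of $y$, where $f \geq \de_0$.
Iterating, we join any point $z$ with $f(z) \geq \de_0$ to a point $z_1 \in \S_{t_1}$ with $f(z_1) \geq \de_0$, by a path of length at most
\[
	C(s(z) - s_1 + 1) \leq C(\rho(z) + 1).
\]
Since $z_1 \notin \BB_b(x)$, we get $b \leq C\rho(z_1) \leq C(\rho(z) + 1)$.
\end{proof}

\subsection{Proof of the blue-shift estimate}

\begin{proof}[Proof of Theorem \ref{thm: blue}]
Let $\de \in (0, 1)$ be a small uniform constant, to be chosen at the end.
The constants $C$, $C_1$ and $K_0$ in this proof are independent of $\de$ and $A$, whereas $t_1$ is small in terms of both.
In particular, $t_1^\b \leq \de$.

\noindent\textbf{Step 1: Localisation.}
By Proposition \ref{prop: persistence} and Lemma \ref{le: Liouville}, there is an $r = ct_1^{-1/13}$ such that $f < \de_0$ and \eqref{eq: close} hold on $\{\rho \leq r\}$, and this set meets $\S_{t_1}$ only in $\BB$.
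Define
\[
	\chi := \max\big(e^{-\de\rho} - e^{-\de r}, 0\big), \quad \theta := \chi + e^{-\de r}.
\]
Then $t\abs{\n\chi} \leq C\de\theta$, and Lemma \ref{le: interpolation} applies with the weight $\theta$.
We work on the interval $s_1 \leq s \leq s_2$, where
\[
	s_1 := -\log t_1, \quad s_2 - s_1 := (m+1)(A+1)s_1.
\]
By \eqref{eq: int two} and \eqref{eq: crude}, the global energies $F_m$ and $F_{m+1}$ are bounded by a power of $1/t_1$ on this interval, and so is $1/t$.
Since $e^{-\de r}$ decays faster than any power of $t_1$, we have
\begin{equation} \label{eq: tail}
	\int_{\S_t} (R_j^2 + R_0^2)\, \theta\, d\mu \leq \int_{\S_t} R_j^2\, \chi\, d\mu + Ct^2, \qquad j = m, m+1.
\end{equation}

\noindent\textbf{Step 2: The energy of each boost weight.}
On the support of $\chi$, equations \eqref{eq: evolution}, \eqref{eq: projection} and \eqref{eq: close} show that $P$ is within $C\de$ of the projection onto $\xi$, and that $DP$ and $\d_s P$ are $O(\de)$.
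Hence, for $\abs Y \leq 1$,
\[
	t\n_Y n = g(Y, \xi)\xi + O(\de), \quad t\n_Y \xi = g(Y, \xi)n + O(\de),
\]
and so $t\n_Y\ell_\pm = \pm g(Y, \xi)\ell_\pm + O(\de)$.
Let $\fa_w$ be the scalar product of the parts of boost weight $w$.
On covectors, we have $\fa_{\pm1} = \ell_\pm \otimes \ell_\pm$ and $\fa_0 = g^{-1} + \ell_+ \otimes \ell_- + \ell_- \otimes \ell_+$.
Taking tensor products, we get
\[
	t\n_Y\fa_w = 2w\, g(Y, \xi)\, \fa_w + O(\de)
\]
on covariant tensors of any fixed rank.

Let $u := \n^{m-1}\Rm$, whose weights satisfy $\abs w \leq m + 1$, and let $T_w$ be the tensor $T$ defined by $\fa_w$.
Write
\[
	a_w^\pm := \fa_w(\n_{\ell_\pm}u, \n_{\ell_\pm}u), \quad a_w^0 := \sum_{i = 2, 3} \fa_w(\n_{e_i}u, \n_{e_i}u).
\]
Then $2T_w(n, n) = a_w^+ + a_w^- + a_w^0$, and \eqref{eq: div T} gives
\begin{align}
	2t\big(\div(T_w(n)) - \NN\big) &= 2T_w(\xi, \xi) + 4w\, \fa_w(\n_\xi u, \n_n u) + O(\de)\abs{\n u}^2 \nonumber \\
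		&= (1 + 2w)a_w^+ + (1 - 2w)a_w^- - a_w^0 + O(\de)\abs{\n u}^2. \label{eq: rates}
\end{align}
The largest coefficient in \eqref{eq: rates} is $2m + 3$.
It occurs precisely for $a_{m+1}^+$ and $a_{-m-1}^-$, which are the squared norms of the parts of $\n^m\Rm$ of weights $\pm(m+2)$.
For $\abs w \leq m$, all coefficients are at most $2m + 1$.
Define
\begin{align*}
	F &:= 2t^{2m+3} \int_{\S_t} \sum_{\abs w \leq m+1} T_w(n, n)\, \chi\, d\vol = \int_{\S_t} R_m^2\, \chi\, d\mu, \\
	G &:= 2t^{2m+3} \int_{\S_t} \sum_{\abs w \leq m} T_w(n, n)\, \chi\, d\vol.
\end{align*}
Both sums are independent of the sign of $\xi$.
We claim that
\begin{equation} \label{eq: G perp}
	G \leq \int_{\S_t} (R_m^\perp)^2 \chi\, d\mu \leq CG + C(\de F + t^2).
\end{equation}
The first inequality is clear.
For the second, consider a component of $\n u$ which contributes to $R_m^\perp$ but not to $G$.
Its $m - 1 \geq 1$ inner derivatives are all along $\ell_+$, or all along $\ell_-$, and its outer derivative is along a different frame vector.
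Exchanging the two outermost derivatives turns it into a component which contributes to $G$.
The normalised commutator is bounded by $CR_0R_{m-2}$, so \eqref{eq: G perp} follows from \eqref{eq: product} and \eqref{eq: tail}.

We now apply \eqref{eq: Stokes} with $X = \chi n$, and use $\abs{N - 1} \leq \de$, \eqref{eq: nonlinear} and (\ref{eq: tail}--\ref{eq: G perp}).
The factor $t^{2m+3}$ subtracts $2m + 3$ from each coefficient in \eqref{eq: rates}.
We obtain
\begin{align}
	F' &\geq -K_0G - C(\de F + t^2), \label{eq: F} \\
	G' &\leq -2G + C(\de F + t^2). \label{eq: G}
\end{align}
The same computation, with $m + 1$ in place of $m$, shows that $\widetilde F := \int_{\S_t} R_{m+1}^2\, \chi\, d\mu$ satisfies
\begin{equation} \label{eq: F tilde}
	\widetilde F' \leq C(\de\widetilde F + t^2).
\end{equation}

\noindent\textbf{Step 3: Interpolation.}
Let $\Phi := F - K_0G$ and assume that $\Phi(s_1) \geq 1$.
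By \eqref{eq: F} and \eqref{eq: G},
\[
	\Phi' \geq K_0G - C_1\de(\Phi + K_0G) - C_1t^2 \geq -C_1\de\Phi - C_1t^2,
\]
provided $C_1\de \leq 1$.
We take $C_1$ at least as large as the constant in \eqref{eq: F tilde}.
Integrating this inequality and \eqref{eq: F tilde}, we get for small $t_1$
\[
	F(s_2) \geq \Phi(s_2) \geq \tfrac12 e^{-C_1\de(s_2 - s_1)}, \qquad \widetilde F(s_2) \leq 2e^{C_1\de(s_2 - s_1) + As_1}.
\]
On the other hand, \eqref{eq: int two}, \eqref{eq: tail} and Assumption \ref{ass: small} give
\[
	F(s_2) \leq Ce^{-2s_2/(m+1)}\big(\widetilde F(s_2) + 1\big).
\]
We choose $\de$ such that $2C_1\de \leq 1/(m+1)$.
The last three inequalities then imply
\[
	1 \leq Ce^{-(s_2 - s_1)/(m+1) + As_1} = Ct_1,
\]
which is false for small $t_1$.
Hence $F(s_1) < K_0G(s_1) + 1$.
On $\S_{t_1}$, the function $\chi \leq 1$ vanishes outside $\BB$ and is at least $1/4$ on $\BB_1(x)$.
The theorem now follows from the first inequality in \eqref{eq: G perp}.
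\end{proof}

\section{Generic curvature blow-up} \label{sec: generic}

In this section we construct perturbations which violate Theorem \ref{thm: blue}, and deduce Theorem \ref{thm: main}.
Let $\CC_{\Lambda, \b} \subset \CC$ be the set of data satisfying Assumption \ref{ass: small}.

\subsection{Perturbations close to the singularity}

Fix $(q, k) \in \CC_{\Lambda, \b}$, with development $(M, g)$.
From now on, the constants may depend on all derivatives of these fixed data, but not on $t_1$ or on the frequency $\o$ introduced below.
Sobolev norms are taken in a fixed atlas.
By Lemma \ref{le: polynomial}, they are equivalent on $\{t \geq t_1\}$ to the corresponding geometric norms up to factors $t_1^{-C}$.
For the same reason, the Sobolev, product and elliptic estimates of any fixed order on these leaves hold with constants $t_1^{-C}$, for $t_1 \leq 1/2$.

\begin{lemma}[Cauchy stability with polynomial loss] \label{le: stability}
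Let $\UU$ be a neighbourhood of $(q, k)$ in $\CC$.
There are $l \in \mathbb N$ and $C_* > 0$ such that the following holds for small $t_1$.
If smooth vacuum data $(\tilde q, \tilde k)$ satisfy
\[
	\lVert \tilde q - q_{t_1} \rVert_{H^l} + \lVert \tilde k - k_{t_1} \rVert_{H^l} \leq t_1^{C_*},
\]
then their maximal development contains a Cauchy hypersurface whose induced data belong to $\UU$.
\end{lemma}
\begin{proof}
The CMC foliation of $g$ extends to $t \leq 1 + \epsilon$, for some $\epsilon > 0$.
We solve the vacuum equations for $\tilde g = g + h$ to the future of $\S_{t_1}$, in the wave gauge relative to $g$, see \cite{RinBook}.
The reduced equations have the form
\begin{equation} \label{eq: reduced}
	\tilde g^{ab}\n_a\n_b h = A_1(h) * \Rm * h + A_2(h) * \n h * \n h,
\end{equation}
where $\n$ and $\Rm$ belong to $g$, and $A_1, A_2$ are smooth near $h = 0$.
We keep the initial lapse and shift, and determine their time derivatives from the gauge condition.
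Solutions of \eqref{eq: reduced} are then vacuum metrics.
For a large constant $C_0$, consider
\[
	\mathcal E(t) := \int_{\S_t} \Big(\abs h^2 + \sum_{j = 1}^l t_1^{C_0(j-1)} t^{2j} \abs{\n^j h}^2\Big) d\vol.
\]
Initially, $\mathcal E(t_1) \leq t_1^{2C_* - C}$.

We commute \eqref{eq: reduced} with $\n^{j-1}$ and use the multiplier $n$.
The terms involving $\n n$, and the linear source term for $j = 1$, contribute at most $C\mathcal E/t$ to $d\mathcal E/dt$, since $t\abs{\n n}$ and $t^2\abs\Rm$ are bounded.
The same holds for the derivative of $\int \abs h^2 d\vol$.
For $j \geq 2$, the linear source terms are $\n^a\Rm * \n^b h$ with $a + b = j - 1$.
They contribute at most $t_1^{C_0/2 - C}\mathcal E$, with $C$ independent of $C_0$, which is at most $\mathcal E$ for large $C_0$.
All other terms are at least cubic.
As usual for quasilinear wave equations, we form the energies with $\tilde g$ in place of $g$ to avoid a loss of derivatives, which changes $\mathcal E$ by a bounded factor.
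For $l \geq 5$, the Sobolev inequalities then give
\[
	\frac{d\mathcal E}{dt} \leq \frac Ct\mathcal E + t_1^{-C}\mathcal E^{3/2},
\]
as long as $\mathcal E$ is smaller than a large fixed power of $t_1$.

If $C_*$ is large, a continuity argument shows that $h$ exists up to $t = 1 + \epsilon$, with $\mathcal E \leq t_1^{2C_* - C}$.
The level sets of $t$ are then spacelike Cauchy hypersurfaces for $\tilde g$, and $h \to 0$ in $C^{l-2}$ near $\S_1$ as $t_1 \to 0$.
By the implicit function theorem, there is a graph over $\S_1$ with mean curvature $1$ for $\tilde g$.
Its data tend to $(q, k)$ in any prescribed $C^j$-norm, if $l$ is large enough.
Since $\UU$ contains a $C^j$-neighbourhood of $(q, k)$ for some $j$, this proves the lemma.
\end{proof}

We insert the wave by the conformal method, see \cite{Ise}.
The only difficulty is that $\hq$ may have approximate conformal Killing vector fields.
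We avoid them by counting dimensions.

\begin{lemma}[Wave packets] \label{le: packet}
Let $m \geq 2$ and $\o := t_1^{-b}$, where $b$ is a large enough constant and $t_1$ is small.
Let $x \in \S_{t_1}$ and let $v$ be a $\hq$-unit vector at $x$.
Then there are smooth vacuum data of mean curvature $1$, with metric $\hq_\o$ and Weingarten map $P_\o$, such that
\begin{equation} \label{eq: packet small}
	\norm{\hq_\o - \hq}_{H^m} + \norm{P_\o - P}_{H^m} \leq t_1^{-C}\o^{-1/2}.
\end{equation}
Each of their higher Sobolev norms is bounded by a power of $1/t_1$, depending on $b$.
On the initial hypersurface, the curvature $\Rm_\o$ of their development satisfies
\begin{equation} \label{eq: packet curvature}
	\big\lVert \n^m\Rm_\o - \o^{1/2}Y \big\rVert_{L^2(\mu)} \leq t_1^{-C}, \qquad c \leq \norm Y_{L^2(\mu)} \leq C.
\end{equation}
Here $Y$ is supported in $\BB_{t_1}(x)$.
It has only the boost weights $\pm(m+2)$ with respect to a unit vector field which differs by at most $t_1$ from the radially parallel extension of $v$.
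The constants $c$ and $C$ are independent of $b$.
\end{lemma}
\begin{proof}
We work in the rescaled spacetime, in which $\S_{t_1}$ has data $(\hq, P)$.
Let $\varphi$ be a linear function in a chart around $x$, with $\grad(\varphi)|_x = v$.
On a coordinate ball of radius $t_1^C$, contained in $\BB_{t_1}(x)$, the vector field $\grad(\varphi)$ differs by at most $t_1/4$ from the radially parallel extension of $v$.

Let $\mathbb L$ be the conformal Killing operator of $\hq$, and let $\mathcal V$ be the span of the eigenfields of the non-negative elliptic operator $-\div\,\mathbb L$ with eigenvalue at most $1$.
Elliptic estimates give $\norm W_{L^\infty} \leq t_1^{-C}\norm W_{L^2}$ for $W \in \mathcal V$.
An $L^2$-orthonormal basis of $\mathcal V$ thus satisfies $\sum_i \abs{W_i}^2 \leq t_1^{-C}$ pointwise, and integration gives $\dim\mathcal V \leq t_1^{-C}$.

Choose $\dim\mathcal V + 1$ disjoint balls of polynomially small radius in our coordinate ball.
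On each of them, let $\alpha_i$ be a bump function times $\vartheta_2 \otimes \vartheta_2 - \vartheta_3 \otimes \vartheta_3$, where $\vartheta_2, \vartheta_3$ are orthonormal one-forms orthogonal to $d\varphi$.
There is a linear combination $\alpha$ of the $\alpha_i$, with $\norm\alpha_{L^2(\mu)} = 1$, such that
\[
	\div(\alpha\cos(\o\varphi)) = \cos(\o\varphi)\div(\alpha)
\]
is $L^2$-orthogonal to $\mathcal V$.
The coefficients depend on $\o$, but each derivative of $\alpha$ is bounded by $t_1^{-C}$ independently of $\o$, since the supports are disjoint.
We can therefore solve $\div(\mathbb LW) = \cos(\o\varphi)\div(\alpha)$ with $\norm W_{H^{m+2}} \leq t_1^{-C}\o^m$.
The tensor
\[
	\eta := \o^{-m-1/2}\big(\alpha\cos(\o\varphi) - \mathbb LW\big)
\]
is trace free and divergence free, and $\norm\eta_{H^m} \leq t_1^{-C}\o^{-1/2}$.

Let $\mathring P$ be the trace free part of $P$, viewed as a $2$-tensor.
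The metric and second fundamental form
\[
	\hq_\o := \psi^4\hq, \qquad k_\o := \psi^{-2}(\mathring P + \eta) + \tfrac13\hq_\o
\]
solve the constraints with mean curvature $1$, if $\psi > 0$ solves the Lichnerowicz equation
\[
	-8\Delta\psi + \big(\lvert\mathring P\rvert^2 - \tfrac23\big)\psi + \tfrac23\psi^5 = \lvert\mathring P + \eta\rvert^2\psi^{-7}.
\]
For $\eta = 0$ we have the solution $\psi = 1$, at which the linearisation is $-8\Delta + 8\lvert\mathring P\rvert^2 + \frac83$.
Its inverse from $H^m$ to $H^{m+2}$ has norm at most $t_1^{-C}$.
For large $b$, the contraction mapping principle gives a solution with $\norm{\psi - 1}_{H^{m+2}} \leq t_1^{-C}\o^{-1/2}$.
This proves \eqref{eq: packet small}, and elliptic regularity gives the polynomial bounds on the higher norms.
We also get
\begin{equation} \label{eq: remainder}
	\norm{\hq_\o}_{H^{m+2}} + \norm{k_\o}_{H^m} + \big\lVert k_\o - \o^{-m-1/2}\alpha\cos(\o\varphi) \big\rVert_{H^{m+1}} \leq t_1^{-C}.
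\end{equation}

In Gaussian coordinates, the vacuum equations express $\n^m\Rm_\o$ on the initial hypersurface as a universal polynomial in $\hq_\o^{-1}$ and the spatial derivatives $\d^i\hq_\o$ and $\d^jk_\o$.
If these derivatives are given the orders $i$ and $j + 1$, then each term has total order $m + 2$.
By \eqref{eq: remainder}, all terms are bounded in $L^2$ by $t_1^{-C}$, except those which are linear in $\d^{m+1}k_\o$.
In these, up to an error of the same size, we may replace $\hq_\o$ by $\hq$ and let all derivatives fall on $\cos(\o\varphi)$.

The remaining expression is algebraic in $\alpha$ and $d\varphi$.
It can be computed at each point from the linearised equations on Minkowski space, with $\alpha$ and $d\varphi$ constant.
The linearised metric which vanishes initially and has second fundamental form $\alpha\cos(\o\varphi)$ is
\[
	\frac\alpha{\o\abs{d\varphi}}\Big(\sin\big(\o(\varphi + \abs{d\varphi}x^0)\big) - \sin\big(\o(\varphi - \abs{d\varphi}x^0)\big)\Big).
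\]
These are two plane waves with the lightlike covectors $\zeta_\pm := d\varphi \pm \abs{d\varphi}dx^0$.
Hence the first estimate in \eqref{eq: packet curvature} holds with $Y$ a non-zero universal multiple of
\[
	\frac{\cos^{(m+1)}(\o\varphi)}{\abs{d\varphi}} \sum_\pm \pm\, \zeta_\pm^{\otimes m} \otimes \big((\zeta_\pm \otimes \zeta_\pm) \wedge \alpha\big),
\]
where $\wedge$ is the Kulkarni-Nomizu product.
The two summands have the two extreme boost weights with respect to $\grad(\varphi)/\abs{d\varphi}$.
In particular they are orthogonal, and their norms are comparable to $\abs\alpha$.
Finally, integration by parts gives
\[
	\int \abs\alpha^2\big(\cos^{(m+1)}(\o\varphi)\big)^2 d\mu = \tfrac12 + O(t_1^{-C}\o^{-1}),
\]
which proves the bounds on $Y$.
\end{proof}

\subsection{Proof of curvature blow-up}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We have to show that $\CC_{\Lambda, \b}$ is closed and has empty interior.
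Assume that the bound in Assumption \ref{ass: small} fails at a point of a leaf $\S_{t}$.
By Cauchy stability and the implicit function theorem, the foliation on $[t, 1]$ persists for nearby data and depends continuously on them.
The bound thus fails for nearby data as well, so $\CC_{\Lambda, \b}$ is closed.

Assume now that $\CC_{\Lambda, \b}$ contains a non-empty open subset $\UU$ of $\CC$.
Shrinking $\UU$, we may use the same uniform constants for all data in $\UU$.

Let $(q, k) \in \UU$, let $l$ be given by Lemma \ref{le: stability} and fix $m \geq \max(l, 2)$.
Apply Lemma \ref{le: packet} and scale the resulting data back to mean curvature $1/t_1$.
If $b$ is fixed large enough, then \eqref{eq: packet small} shows that Lemma \ref{le: stability} applies for all small $t_1$.
The perturbed spacetime is therefore the maximal development of an element of $\UU$.
Its past CMC foliation has $t_* = 0$, by Lemma \ref{le: polynomial}.
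By uniqueness of CMC hypersurfaces, the perturbed data are those of its leaf $\S_{t_1}$.

For large $b$, \eqref{eq: packet curvature} shows that the perturbed spacetime is not flat.
We may therefore start again and assume that the development of $(q, k)$ is not flat.
For small $t_1$, choose $x \in \S_{t_1}$ as in Proposition \ref{prop: ball}, and let $v$ be a $\hq$-unit eigenvector for the largest eigenvalue of $P$ at $x$.
We carry out the above perturbation with these $x$ and $v$.

Let us check that Theorem \ref{thm: blue} applies to the perturbed spacetime.
For large $b$, the normalised data change by at most $t_1$ in $C^0$, measured with $\hq$.
Hence $f < \de_0$ holds for the perturbed data, on their ball $\BB$ with centre $x$ and radius $t_1^{-1/13}$.
By Lemma \ref{le: packet}, we have $\int R_{m+1}^2\, d\mu \leq t_1^{-A}$, where $A$ depends on $b$ but not on $t_1$.
For all small $t_1$, the perturbed spacetime therefore satisfies
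\begin{equation} \label{eq: final}
	\int_{\BB_1(x)} R_m^2\, d\mu \leq K\int_\BB (R_m^\perp)^2 d\mu + K.
\end{equation}

By Lemma \ref{le: R1}, $DP$ is bounded, and the largest eigenvalue of $P$ is separated from the others near $x$.
On the support of $Y$, the corresponding eigenvector of $P_\o$ thus differs by $O(t_1)$ from the unit vector field in Lemma \ref{le: packet}.
The part of $Y$ which contributes to $R_m^\perp$ is consequently bounded by $Ct_1\abs Y$.
Inserting \eqref{eq: packet curvature} into \eqref{eq: final}, we get
\[
	c\,\o \leq Ct_1^2\,\o + t_1^{-C},
\]
with $c$ and $C$ independent of $b$ and $t_1$.
Recall that $\o = t_1^{-b}$.
Fixing $b$ large enough and letting $t_1 \to 0$, we reach a contradiction.
Hence $\CC_{\Lambda, \b}$ has empty interior.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: main}]
Intersect the open dense sets of Theorem \ref{thm: main} for $\Lambda = j$ and $\gamma = 1 - 1/j$, over all integers $j \geq 1$.
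For data in the intersection, $t^\gamma\abs\Rm$ is unbounded for every $\gamma < 1$.
Since it is bounded on each compact slab $\{t_1 \leq t \leq 1\}$ with $t_1 > t_*$, the claim follows.
\end{proof}

\end{document}
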